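\documentclass[11pt,reqno]{amsart}
\usepackage[OT2,T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\DeclareSymbolFont{cyrletters}{OT2}{wncyr}{m}{n}
\DeclareMathSymbol{\Sha}{\mathalpha}{cyrletters}{"58}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{MT}{Main Theorem}
\renewcommand{\theMT}{\Alph{MT}}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Fb}{\overline{\mathbb{F}}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\K}{\mathrm{K}}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\Gal}{Gal}

\title[Kato and Kuzumaki's conjecture for $p$-adic function fields]{On Kato and Kuzumaki's conjecture for function fields of $p$-adic curves}
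\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove Kato and Kuzumaki's conjecture for the function field of a curve over a $p$-adic field: such a field is $C_i^q$ if and only if $i+q\geq 3$. Nothing is assumed about the curve, the prime $p$ or the degrees of the hypersurfaces. We also prove that the function field of a $p$-adic variety of any dimension $m$ is $C_{m+1}^1$ and $C_{m+2}^0$. These indices are optimal.

\medskip
\textbf{MSC Classes:} 11E76, 12G05, 12G10, 14G05, 14G22, 19D45.
\end{abstract}

\maketitle

\section{Introduction}

In \cite{KK}, Kato and Kuzumaki proposed to read the cohomological dimension of a field from its hypersurfaces of low degree, by means of norms in Milnor $K$-theory. For a scheme $Z$ of finite type over a field $K$, let $N_q(Z/K)\subset \K_q(K)$ be the sum of the groups $N_{L/K}(\K_q(L))$, taken over the finite extensions $L/K$ with $Z(L)\neq\emptyset$. The field $K$ is called $C_i^q$ if $N_q(Z/L)=\K_q(L)$ whenever $L/K$ is finite and $Z\subset\PP^n_L$ is a hypersurface of degree $d$ with $d^i\leq n$. For $q=0$, this asks for a zero-cycle of degree $1$.

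Their conjecture says that a perfect field is $C_i^q$ exactly when its cohomological dimension is at most $i+q$. The case $i=0$ is a consequence of the Bloch--Kato conjecture. There are counterexamples in general (\cite{Mer}, \cite{CTM}), but they come from transfinite constructions, and the question remains for the fields of arithmetic and geometry.

Wittenberg \cite{Wit} proved the $C_1^1$-property for $p$-adic fields and totally imaginary number fields. Izquierdo \cite{Izq18} proved the conjecture for complex function fields, and Gambardella and Kartas \cite{GK} for iterated Laurent series over them. Gambardella and Shaw \cite{GS} studied how norm groups behave under field extensions, with applications to $\F_p(x_1,\ldots,x_n)$.

Let now $K$ be the function field of a curve $C$ over a $p$-adic field $k$. Its cohomological dimension is $3$, so the properties to be proved are $C_1^2$, $C_2^1$ and $C_3^0$. Izquierdo and Lucchini Arteche \cite{ILA} showed that $K$ has the weaker property $C_2^2$. They also showed that $N_2(Z/K)=\K_2(K)$ in the range $d\leq n$ if $C$ has a point over an unramified extension of $k$. Gambardella \cite{Gam} extended this work to curves over higher local fields. The cases $q=0$ and $q=1$ are left open in \cite{ILA}. We settle them, in every dimension.

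\begin{MT}\label{MTA}
A finitely generated extension of transcendence degree $m$ of a $p$-adic field is $C_{m+1}^1$ and $C_{m+2}^0$.
\end{MT}

For $m=1$, this replaces $C_2^2$ by $C_2^1$. For $m=0$, it contains the $C_2^0$-property of $p$-adic fields, the other assertion being Wittenberg's theorem. We then remove the hypothesis on $C$ from the second result of \cite{ILA}, and obtain the whole conjecture for curves.

\begin{MT}\label{MTB}
The function field of a curve over a $p$-adic field is $C_i^q$ if and only if $i+q\geq 3$.
\end{MT}

In transcendence degree $m\geq2$, the expected properties $C_{m+2-q}^q$ with $2\leq q\leq m+1$ are not proved here.

Section \ref{prel} collects notations and the results we quote. Section \ref{secW} constructs a family of $C_2$ fields. Section \ref{sec21} proves Theorem \ref{th21}, from which Main Theorem \ref{MTA} follows. Section \ref{sec12} proves Main Theorem \ref{MTB}.

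\subsection*{Ideas of proof for Main Theorem \ref{MTA}}
The central case is that of a variety $Z$ over $k(t)$ defined by forms in the $C_2$ range, and of the element $-t$. As in \cite{Wit}, \cite{Izq18} and \cite{GK}, we look for extensions from which this element is a norm and over which $Z$ acquires points. In equal characteristic one can take extensions of $\F_p(t)$. Here we use Witt vectors over an extension of $\F_p((u))$ as a substitute, with $t$ in the role of the Teichm\"uller lift $[u]$. There are three steps.
\begin{enumerate}
\item \emph{Solve the problem locally.} For a suitable valuation ring $V\supset\F_p[[u]]$, the completed residue fields of $W(V)$ are $C_2$. We bound codimensions in spaces of jets, and let Galois conjugate families of jets collide in order to produce a Galois invariant valuation.
\item \emph{Return to curves.} After rescaling $t$, all the difficulty lies in an annulus inside the open unit disc. We lift the finite layers of $V$ to curves from which $-t$ is a norm. Over one of them, $Z$ has a point near every point of the Berkovich space.
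\item \emph{Patch.} On such a curve, every function lies in the norm group of $Z$.
\end{enumerate}
The use of codimensions of contact loci in (1) is modelled on \cite{ELM}. Galois invariance of an extremal object is also behind Koll\'ar's proof of Ax's conjecture in characteristic zero \cite{Kol}, and Lemma \ref{merge} is analogous to the subadditivity used by Xu and Zhuang \cite{XZ}. The use of tame fields follows \cite{GK}, and the degree of a Witt vector comes from \cite{FF}. Step (3) is a form of patching (\cite{HHK}, \cite{Meh}).

\subsection*{Ideas of proof for Main Theorem \ref{MTB}}
Only $C_1^2$ remains. By \cite{ILA}, it holds after any extension of constants that gives $C$ a point, and the obstruction to descending is dual to a Tate--Shafarevich group. We detect this group at the vertices of a skeleton of $C$, and show that at each vertex the closed points of $Z$ detect all cohomology classes of degree one.

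\section{Notations and preliminaries}\label{prel}

\subsection*{Fields of interest}
Throughout, $k$ is a finite extension of $\Q_p$, with ring of integers $\OO$, uniformizer $\pi$ and residue field $\F$. For $\kappa/\F$ algebraic, $k_\kappa$ is the unramified algebraic extension of $k$ with residue field $\kappa$. A \emph{complete field over $k$} is a field complete for a real absolute value extending that of $k$. The valuation ring of a valued field $H$ is written $\OO_H$.

\subsection*{The $C_i^q$ and $C_i$ properties}
If $L/K$ is finite, the norm maps $N_q(Z/L)$ into $N_q(Z/K)$. The property $C_i^q$ implies $C_{i+1}^q$ and, by the projection formula, $C_i^{q+1}$.

A \emph{$(\rho,d,N)$-system} is a tuple of $\rho$ forms of degree $d\geq1$ in $N$ variables. A field is $C_i$ if and only if every such system with $N>\rho d^i$ has a non-trivial zero. If $H$ is $C_i$, then its extensions of transcendence degree $j$ are $C_{i+j}$, and $H((T))$ is $C_{i+1}$. See \cite{Lan}, \cite{Nag} and \cite{Gre}.

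\subsection*{Approximation}
\begin{itemize}
\item[(A1)] A scheme of finite type over a henselian discretely valued field of characteristic $0$ has a rational point if it has one over the completion \cite{Gre}.
\item[(A2)] If $H$ is a complete field over $k$, a finitely presented $\OO_H$-scheme with points modulo every power of $\pi$ has an $\OO_H$-point \cite[Theorem 1.2]{MB}.
\item[(A3)] A regular homomorphism of noetherian rings is a filtered colimit of smooth ones (N\'eron, Popescu; \cite[Tag 07GC]{Sta}).
\end{itemize}

\subsection*{Witt vectors}
For a perfect $\F$-algebra $A$, let $W(A)$ be the ring of Witt vectors of $A$ with scalars extended to $\OO$, and let $W_M(A)=W(A)/\pi^M$. Every element is uniquely a sum $\sum_{j\geq0}[a_j]\pi^j$, and we call the $a_j$ its \emph{digits}. We use the following facts (\cite[Chapters 1 and 2]{FF}).
\begin{itemize}
\item[(W1)] The digits of a sum or a product are \emph{perfect polynomials} in the digits of the terms, that is, polynomials with exponents in $\Z[1/p]_{\geq0}$. Multiplication by $[a]$ multiplies all digits by $a$.
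\item[(W2)] If $x\in W_M(A)$ has $0$-th digit $a$, then $x^{p^M}=[a]^{p^M}$.
\item[(W3)] If $H$ is a complete field over $k$, every $\F$-algebra homomorphism $\phi:A\to\OO_H/\pi$ lifts to a unique $\OO$-algebra homomorphism $\theta:W(A)\to\OO_H$. One has $\theta([a])=\lim b_m^{p^m}$, for any lifts $b_m$ of $\phi(a^{1/p^m})$.
\end{itemize}
When $A$ is a valuation ring, the \emph{degree} of $x\in W(A)$ is the least $j$ for which $a_j$ is a unit, and $\infty$ if there is none. It is the $\pi$-adic valuation of the image of $x$ in the Witt vectors of the residue field, so $\deg(xy)=\deg x+\deg y$. The degree of a tuple is the least degree of its entries.

\subsection*{Tame fields}
A field is PAC if every geometrically integral variety over it has a rational point. Infinite algebraic extensions of finite fields are PAC, and a PAC field is existentially closed in its regular extensions \cite[Chapter 11]{FJ}. We say that a henselian, non-trivially valued field $F$ is \emph{of type (T)} if its algebraic closure is unramified over it and its residue field is PAC. Such a field is tame in the sense of \cite{Kuh}, its value group is divisible and its residue field is perfect.
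\begin{itemize}
\item[(T1)] A field of type (T) is existentially closed, as a valued field, in every extension whose residue extension is regular.
\item[(T2)] Over a field of type (T), a proper scheme $Z$ with $\chi(Z,\OO_Z)=1$ has a zero-cycle of degree $1$.
\end{itemize}
The first fact is \cite[Theorem 1.4]{Kuh}, since a non-trivial divisible ordered group is existentially closed in every ordered extension. For the second, recall that a field is \emph{strongly $C_1^0$} if, over its finite extensions, the index of a proper scheme divides the Euler characteristic of each coherent sheaf. A perfect PAC field has this property: the d\'evissage of \cite[Proposition 2.1]{Wit} reduces it to the structure sheaf of a normal integral variety, and such a variety has a point over its field of constants. By \cite[Theorem C]{GK}, the property passes from the residue field to any tame field with divisible value group.

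\subsection*{Berkovich curves}
Let $C$ be a smooth projective connected $k$-curve with function field $K$. The space $C^\an$ is compact of dimension $1$, so abelian sheaves on it have no $H^2$. The sheaf $\mathcal M$ of meromorphic functions has fields as stalks and $K$ as ring of global sections, and GAGA holds \cite[Chapter 3]{Ber90}. We write $\mathcal H(w)$ for the completed residue field at $w$. A finite morphism that is \'etale at a point, with trivial extension of completed residue fields, is a local isomorphism there \cite[Theorem 3.4.1]{Ber93}.

The rest of this section is needed only in Section \ref{sec12}, and there $C$ is geometrically integral.
\begin{itemize}
\item[(B1)] A cyclic extension of $K$ that splits completely at every closed point of $C$ comes from a topological covering of $C^\an$. In particular it splits over every $\mathcal H(w)$. See \cite{Sai}; this also follows from \cite[Corollary 2.9]{Kat} and duality, as in the proof of \cite[Lemma 3.12]{ILA}, because $C^\an$ has the homotopy type of the reduction graph.
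\item[(B2)] By semistable reduction \cite[Chapter 4]{Ber90}, there is a finite graph $\Gamma\subset C_{\mathbb C_p}^\an$ with vertices of type $2$, on which $\Gal(\bar k/k)$ acts through a finite quotient without reversing edges, such that $\Gamma\to C_{k'}^\an$ is injective and a homotopy equivalence for all large enough finite $k'/k$.
\end{itemize}

\subsection*{Tate--Shafarevich groups and duality}
The groups $\Sha^i(K,-)$ are taken with respect to the completions $K_v$ at the closed points of $C$. For an \'etale $K$-algebra $E$, set $\hat T=\Z[E/K]/\Z$ and
\[
\Sha(E/K)=\ker\Big(\K_2(K)/N\K_2(E)\to\prod_v\K_2(K_v)/N\K_2(E\otimes_KK_v)\Big).
\]
Write $\overline A$ for the quotient of an abelian group $A$ by its maximal divisible subgroup. By \cite[Lemma 3.2]{ILA} and \cite[Theorem 0.1]{Izq16}, there is a perfect pairing of finite groups
\begin{equation}\label{PT}
\Sha(E/K)\times\overline{\Sha^2(K,\hat T)}\to\Q/\Z.
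\end{equation}
The duality of \cite{Izq16} is functorial in the Galois module. By Shapiro's lemma, for $K'/K$ finite, the norm $\Sha(E\otimes_KK'/K')\to\Sha(E/K)$ is therefore dual to the restriction $\overline{\Sha^2(K,\hat T)}\to\overline{\Sha^2(K',\hat T)}$.

\section{On the $C_2$-property for fields generated by Witt vectors}\label{secW}

Fix an infinite algebraic extension $\kappa$ of $\F$, and an automorphism $\sigma$ of $\overline{\F((u))}$ over $\F((u))$ that induces the Frobenius on $\Fb$. Let $F$ be the composite of $\kappa$ and the fixed field of $\sigma$, and let $V=\OO_F$. The procyclic group generated by $\sigma$ maps onto $\hat\Z$, so it meets the inertia group trivially. Hence $F$ is perfect and of type (T), with residue field $\kappa$. This section is devoted to the following result.

\begin{theorem}\label{thW}
Let $H$ be a complete field over $k$ and let $\theta:W(V)\to\OO_H$ be an $\OO$-algebra homomorphism. Assume that $|\theta([u])|<1$ and that the image of $\theta$ generates a dense subfield of $H$. Then $H$ is $C_2$. If $\theta([u])$ is non-zero and algebraic over $k$, then $H$ is $C_1$.
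\end{theorem}

\subsection{Proof of Theorem \ref{thW}}
Steps 1 to 4 prove the next proposition.

\begin{proposition}\label{inv}
Let $\F_0/\F$ be finite and let $f$ be a $(\rho,d,N)$-system over $W(\F_0)[t]$. Let $\xi\in W(\F_0)[t]$ be such that $\xi(0)$ has $\pi$-adic valuation $D<\infty$. Let $c,r\geq1$ be integers with $Nr>\rho dD$. Then there are a perfect valued extension $\Omega$ of $\F_0((t))$, in whose residue field $\F_0$ is algebraically closed, and a vector $x\in W(\OO_\Omega)^N$ with $\deg x<r$ and
\begin{equation}\label{cong}
f([t],x)\equiv0\mod(\xi([t]),[t]^c).
\end{equation}
\end{proposition}

Fix $M\geq\max(r,Dc)$. Since $\pi^D\in(\xi,t)$, we have $\pi^M\in(\xi,t^c)$. Thus \eqref{cong} only depends on $x$ modulo $\pi^M$. Set $\Lambda=W_M(\Fb)$. The letter $\tau$ always denotes a positive multiple of $dp^M$.

\subsubsection{Step 1: Counting dimensions in spaces of jets}
Let $\A_n=(\Lambda[s]/s^n)^N$. The digits of the coefficients identify it with an affine space of dimension $MNn$ over $\Fb$. A perfect polynomial has the same zeros as one of its powers, which is a polynomial, so the usual dimension theory applies to it. A \emph{cone} is an irreducible closed subset of $\A_n$ stable under all the maps $x\mapsto[a]x$. Every cone contains $0$.

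For $0\leq n\leq c\tau$, the ideal $I_n=(\xi(s^\tau),s^n)$ of $W(\Fb)[s]$ contains $\pi^M$. We may therefore set
\[
J(\tau,n)=\{x\in\A_n\mid f(s^\tau,x)\equiv0\bmod I_n\},\qquad\delta(\tau,n)=\codim J(\tau,n).
\]
This set is closed by (W1), and its irreducible components are cones.

\begin{lemma}\label{count}
Let $n=c\tau$, let $Y\subset J(\tau,n)$ be a cone and let $0\leq a\leq\tau/d$ be an integer. If all elements of $Y$ vanish modulo $(\pi^r,s^a)$, then $\codim Y\geq\delta(\tau,n)+a$.
\end{lemma}

\begin{proof}
Let $m<n$. The $\Lambda$-module $I_m/I_{m+1}$ is cyclic and killed by $\xi(0)$, so it has length at most $D$. As $\Lambda$ is self-injective, some $\Lambda$-linear map $W(\Fb)[s]/I_{m+1}\to\Lambda$ is injective on it. An element of $I_m$ then lies in $I_{m+1}$ if and only if the last $D$ digits of its image vanish. So $J(\tau,m+1)$ is cut out by $\rho D$ equations in the preimage of $J(\tau,m)$. It meets every component of this preimage at $0$. Hence
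\begin{equation}\label{step}
\delta(\tau,m+1)\leq\delta(\tau,m)+\rho D.
\end{equation}

The coordinate subspace $(\pi^r,s^a)\A_n$ has codimension $Nra$. It contains $Y$ and $s^a\A_n$, which meet at $0$. So $Y\cap s^a\A_n$ has codimension at most $\codim Y-Nra$ in $s^a\A_n\cong\A_{n-a}$. If $s^ax\in Y$, then $s^{da}f(s^\tau,x)\equiv0$ modulo $I_n$. Since $s$ is not a zero divisor in $W(\Fb)[s]/(\xi(s^\tau))$, this gives $f(s^\tau,x)\equiv0$ modulo $I_{n-da}$. Therefore $\delta(\tau,n-da)\leq\codim Y-Nra$. With \eqref{step}, we obtain
\[
\codim Y\geq\delta(\tau,n)+(Nr-\rho dD)a\geq\delta(\tau,n)+a.\qedhere
\]
\end{proof}

A \emph{cone of level $\tau$} is a cone $Y\subset J(\tau,c\tau)$. We put $\gamma(Y)=\codim Y/\tau$, and let $\gamma_0\geq0$ be the infimum of $\gamma$ over all cones of all levels. In particular, $\delta(\tau,c\tau)\geq\gamma_0\tau$.

\subsubsection{Step 2: Attaching valuations to cones}
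Let $B=\Fb[t,y_{ij}]$, where $1\leq i\leq N$ and $0\leq j<M$. For $h\in B$ and a vector $x$ of Witt vectors, $h(t,x)$ denotes the result of replacing $y_{ij}$ by the $j$-th digit of $x_i$. Let $\mathcal V$ be the set of semivaluations $\nu:B\to[0,\infty]$ with $\nu(t)=1$. It is compact and metrizable for pointwise convergence.

Let $\mathcal V_0\subset\mathcal V$ consist of the semivaluations induced by a perfect real-valued field $\Omega'\supset\Fb(t)$ and a solution $x\in W_M(\OO_{\Omega'})^N$ of \eqref{cong}. This subset is compact. Indeed, let $B'$ be the universal perfect $B$-algebra carrying vectors $a,b\in W_M(B')^\rho$ with $f([t],x)=\xi([t])a+[t]^cb$, where $x$ has digits $y_{ij}$. Then $\mathcal V_0$ is the image of the compact space of semivaluations $B'\to[0,\infty]$ sending $t$ to $1$.

Let $R$ be the perfection of $\Fb[s,z_1,\ldots,z_{M-1}]$, and set
\[
\tilde s=[s]+[z_1]\pi+\cdots+[z_{M-1}]\pi^{M-1}\in W_M(R).
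\]
We use this generic lift of $s$, rather than $[s]$, because it behaves well under changes of variable. Let $Y$ be a cone of level $\tau$. We say that $x\in\Lambda[s]^N$ \emph{lies over $Y$} if its class modulo $s^{c\tau}$ is in $Y$, and we define
\[
\nu_x(h)=\tfrac1\tau\ord_sh(s^\tau,x(\tilde s)),\qquad\nu_Y(h)=\inf\{\nu_x(h)\mid x\text{ lies over }Y\}.
\]

\begin{lemma}\label{val}
We have $\nu_Y\in\mathcal V_0$. If $0<\epsilon\leq1/d$ and $\nu_Y(y_{ij})\geq\epsilon$ for all $i$ and all $j<r$, then $\gamma(Y)\geq\gamma_0+\epsilon$.
\end{lemma}

\begin{proof}
By (W2), $\tilde s^\tau=[s^\tau]$. So if $x$ lies over $Y$, then $x(\tilde s)$ satisfies \eqref{cong} with $t=s^\tau$, and $\nu_x\in\mathcal V_0$. For $m\geq c\tau$, the vectors of polynomials of degree $<m$ lying over $Y$ form an irreducible variety, on which each condition $\nu_x(h)<b$ is open. Finitely many such conditions that can be met separately can thus be met together. Hence $\nu_Y$ is a limit of the $\nu_x$, and it lies in $\mathcal V_0$.

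For the second claim, let $x$ lie over $Y$. Suppose that $x_i\equiv s^bx'$ modulo $\pi^r$, with $x'(0)\not\equiv0$ modulo $\pi^r$. Then one of the first $r$ digits of $x_i([s])$ has order exactly $b$ in $s$. Setting $z=0$ cannot decrease orders, so $b\geq\epsilon\tau$. Lemma \ref{count} thus applies with $a=\lceil\epsilon\tau\rceil\leq\tau/d$.
\end{proof}

\subsubsection{Step 3: Merging cones}

\begin{lemma}\label{merge}
Let $Y_1,\ldots,Y_g$ be cones of level $\tau$. There is a cone $Y$ of level $g\tau$ such that
\[
\gamma(Y)=\frac1g\sum_i\gamma(Y_i)\qquad\text{and}\qquad\nu_Y\geq\frac1g\sum_i\nu_{Y_i}.
\]
\end{lemma}

\begin{proof}
Set $n=c\tau$ and choose distinct $a_1,\ldots,a_g\in\Fb$. For $\lambda\in\Fb$, let $P_\lambda=\prod_i(s-[\lambda a_i])$, with reduction $\bar P_\lambda\in\Fb[s]$.

\emph{Substep 1: construction of $Y$.} For $\lambda\neq0$ and $m\geq1$, the Chinese remainder theorem and the substitution $s'\mapsto P_\lambda$ give isomorphisms
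\begin{equation}\label{crt}
\Lambda[s]/(P_\lambda^m)\cong\prod_i\Lambda[s]/(s-[\lambda a_i])^m\cong\prod_i\Lambda[s']/(s'^m).
\end{equation}
They are defined over $W_M$ of the perfection of $\Fb[\lambda^{\pm1}]$. Regard $\A_{gn}$ as the set of vectors of polynomials of degree $<gn$. Taking $m=n$, we get a bijection $\mathbb G_m\times\A_{gn}\to\mathbb G_m\times\A_n^g$. It is given in both directions by perfect polynomials, so it is a homeomorphism, and it commutes with the maps $x\mapsto[a]x$.

Let $\mathcal Y^\circ$ be the preimage of $\mathbb G_m\times\prod_iY_i$, and let $\mathcal Y$ be its closure in $\mathbb A^1\times\A_{gn}$. It is irreducible and contains $(0,0)$. Let $Y$ be an irreducible component of its fibre at $\lambda=0$. Then $Y$ is a cone of dimension $\sum_i\dim Y_i$, so $\codim Y=\sum_i\codim Y_i$.

\emph{Substep 2: $Y$ has level $g\tau$.} Let $S=\Lambda[s']/(\xi(s'^\tau),s'^n)$. For every $\lambda$, the ring
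\[
\Lambda[s]/(\xi(P_\lambda^\tau),P_\lambda^n)=S[s]/(P_\lambda-s')
\]
is free over $S$ with basis $1,\ldots,s^{g-1}$. The vanishing of $f(P_\lambda^\tau,x)$ in this ring is therefore a closed condition on $(\lambda,x)$. It holds on $\mathcal Y^\circ$ by \eqref{crt}, hence on $\mathcal Y$. Since $P_0=s^g$, we get $Y\subset J(g\tau,gn)$.

\emph{Substep 3: the inequality.} Fix $h\in B$, real numbers $0\leq b_i\leq\nu_{Y_i}(h)$, and $x'\in\Lambda[s]^N$. For $(\lambda,x)\in\mathcal Y$, put
\[
X=x+P_\lambda^nx',\qquad h_{\lambda,x}=h(\bar P_\lambda^\tau,X(\tilde s))\in R.
\]
We claim that, for $(\lambda,x)\in\mathcal Y^\circ$, the order of $h_{\lambda,x}$ along $s=\lambda a_i$ is at least $\tau b_i$.

Let $m\geq n$ be a multiple of $p^M$. By \eqref{crt}, there is a vector $x^{(i)}$ lying over $Y_i$ with $X\equiv x^{(i)}\circ P_\lambda$ modulo $(s-[\lambda a_i])^m$. By (W2), $X(\tilde s)$ and $x^{(i)}(P_\lambda(\tilde s))$ agree modulo $[s-\lambda a_i]^m$. By (W1), their digits agree to order at least $\tau b_i$ along $s=\lambda a_i$ once $m$ is large. Now the $0$-th digit of $P_\lambda(\tilde s)$ is $\bar P_\lambda$. So there is an $\Fb$-algebra endomorphism of $R$ sending $s$ to $\bar P_\lambda$ and $\tilde s$ to $P_\lambda(\tilde s)$. It sends $h(s^\tau,x^{(i)}(\tilde s))$, whose order in $s$ is at least $\tau b_i$, to $h(\bar P_\lambda^\tau,x^{(i)}(P_\lambda(\tilde s)))$. The claim follows.

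Choose $e$ such that $h_{\lambda,x}^{p^e}$ is a polynomial in $s$, $z$, $\lambda$ and the coordinates of $x$. On $\mathcal Y^\circ$, it is divisible by the monic polynomial $\prod_i(s-\lambda a_i)^{\lceil p^e\tau b_i\rceil}$. This is a closed condition, so it holds on $\mathcal Y$. At $\lambda=0$ it gives $\nu_X(h)\geq\frac1g\sum_ib_i$ for $X=x+s^{gn}x'$ with $x\in Y$. Every vector lying over $Y$ is of this form.
\end{proof}

\subsubsection{Step 4: Finding a Galois invariant valuation}

\begin{proof}[Proof of Proposition \ref{inv}]
Let $\mathcal S$ be the set of limits of sequences $(\nu_{Y_m})$ with $\gamma(Y_m)\to\gamma_0$. It is a non-empty compact subset of $\mathcal V_0$. By Lemma \ref{val},
\begin{equation}\label{prim}
\min\{\nu(y_{ij})\mid1\leq i\leq N,\ j<r\}=0\qquad\text{for all }\nu\in\mathcal S.
\end{equation}
Let $B_0=\F_0[t,y_{ij}]$. By compactness and Zorn's lemma, we can choose $\nu=\lim\nu_{Y_m}$ in $\mathcal S$ whose restriction to $B_0$ is maximal for the pointwise order. Let $\Omega_0$ be the completed residue field of $\nu|_{B_0}$. It contains $\F_0((t))$.

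Let $\F_1/\F_0$ be finite with group $G$, and set $B_1=\F_1\otimes_{\F_0}B_0$. Lift the elements of $G$ to automorphisms $\sigma_1,\ldots,\sigma_g$ of $\Fb$. These fix $f$ and $\xi$, so they permute the cones of each level and preserve $\gamma$. Apply Lemma \ref{merge} to the cones $\sigma_i^{-1}Y_m$ and pass to a convergent subsequence. We obtain $\nu'\in\mathcal S$ with
\[
\nu'\geq\frac1g\sum_i\nu\circ\sigma_i.
\]
Then $\nu'\geq\nu$ on $B_0$, and equality holds by maximality. The extensions of $\nu|_{B_0}$ to $B_1$ correspond to the factors of $\F_1\otimes_{\F_0}\Omega_0$, and $G$ permutes them transitively. Hence $\nu'(h)\geq\frac1g\sum_i\nu'(\sigma_ih)$ for all $h\in B_1$. Apply this to the conjugate of $h$ on which $\nu'$ is smallest: all conjugates of $h$ must have the same value. So $\nu'|_{B_1}$ is $G$-invariant, and $\F_1\otimes_{\F_0}\Omega_0$ is a field.

By Hensel's lemma, $\F_0$ is thus algebraically closed in the residue field of $\Omega_0$. The same is true for the perfection $\Omega$ of $\Omega_0$. Let $x\in W(\OO_\Omega)^N$ have the images of the $y_{ij}$ as its first $M$ digits. Then $\deg x<r$ by \eqref{prim}. Since $\nu\in\mathcal V_0$, the congruence \eqref{cong} holds over a complete perfect extension $\Omega'$ of $\Omega$. The map $W_M(\OO_\Omega)\to W_M(\OO_{\Omega'})$ is faithfully flat, because it is so modulo $\pi$ and both rings are flat over $\OO/\pi^M$. Hence \eqref{cong} holds over $\Omega$.
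\end{proof}

\subsubsection{Step 5: Descending to $V$}

\begin{proposition}\label{overV}
Let $f$ be a $(\rho,d,N)$-system over $W(V)$, let $\xi\in W(V)$ and let $r\geq1$ satisfy $Nr>\rho d\deg\xi$. For every $M\geq1$, there is $x\in W(V)^N$ with $\deg x<r$ and $f(x)\equiv0$ modulo $(\xi,\pi^M,[u]^M)$.
\end{proposition}

\begin{proof}
We may assume $M>\max(r,\deg\xi)$. By (W1), the conclusion is an existential statement about the valued field $F$. Its parameters are $u$ and the first $M$ digits of $\xi$ and of the coefficients of $f$.

Let $F_0=\F_0((t))$ be a finite subextension of $F/\F((u))$ containing the $p^M$-th roots of these digits. For such a digit $a$, write $a^{1/p^M}=b(t)+u^Mb'$ with $b\in\F_0[t]$ and $b'\in\F_0[[t]]$, and lift $b$ to $\tilde b\in W(\F_0)[t]$. By (W2), $[a]\equiv\tilde b([t])^{p^M}$ modulo $(\pi^M,[u]^M)$. Modulo this ideal, $f$ and $\xi$ are therefore polynomials in $[t]$, and the constant term of the latter has valuation $\deg\xi$. Moreover $u^M$ is a unit times a power $t^c$. By Proposition \ref{inv}, the existential statement holds in a perfect extension $\Omega(F_0)$ of $F_0$ in whose residue field $\F_0$ is algebraically closed.

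Take the ultraproduct of the $\Omega(F_0)$ along an ultrafilter containing all final segments of the directed set of the $F_0$. This is a valued extension of $F$ in which the statement holds. A polynomial over $\kappa$ with no root in $\kappa$ has no root in its residue field, so the residue extension is regular. We conclude by (T1).
\end{proof}

\subsubsection{Step 6: Proof of Theorem \ref{thW}}

\begin{proof}
Let $v$ be the additive valuation of $H$ with $v(\pi)=1$, and let $w=v\circ\theta$. The value of a tuple is the least value of its entries. Put
\[
\mu(r)=\sup\{w(\xi)\mid\xi\in W(V),\ \deg\xi\leq r\}.
\]
Elements of degree $0$ are units, so $\mu(0)=0$. Set $i=2$ if all $\mu(r)$ are finite, and $i=1$ otherwise. If $\theta([u])$ is non-zero and algebraic over $k$, with minimal polynomial $g\in\OO[T]$, then $g([u])$ has finite degree and lies in $\ker\theta$, so $i=1$. It thus suffices to show that $H$ is $C_i$.

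Let $f$ be a $(\rho,d,N)$-system over $W(V)$ with $N>\rho d^i$. We claim that $w(f(x))-dw(x)$ is unbounded above as $x$ runs through the vectors with $\theta(x)\neq0$. Fix an integer $b\geq1$. As $w(\pi)$ and $w([u])$ are positive, we can make $w(\pi^M)$ and $w([u]^M)$ as large as we like in Proposition \ref{overV}.

If $i=2$, take $r>\rho db$ and an element $\xi_0$ of degree at most $r$ with $w(\xi_0)\geq\mu(r)-1$. Then $\xi=\pi^b\xi_0^d$ satisfies $\rho d\deg\xi\leq\rho db+\rho d^2r<Nr$. Proposition \ref{overV} gives $x$ with
\[
w(x)\leq\mu(r),\qquad w(f(x))\geq b+d\mu(r)-d.
\]
If $i=1$, let $r\geq1$ be minimal with $\mu(r)=\infty$. Take $\xi$ of degree at most $r$ with $w(\xi)\geq b$. As $Nr>\rho dr$, Proposition \ref{overV} gives $x$ with
\[
w(x)\leq\mu(r-1)<\infty,\qquad w(f(x))\geq b.
\]
Since $b$ is arbitrary, the claim holds in both cases.

Let now $f$ be a system over $\OO_H$ with $N>\rho d^i$. Modulo any given power of $\pi$, it agrees with a system whose coefficients are fractions of elements of $\theta(W(V))$. Clear denominators, apply the claim, and divide $\theta(x)$ by an entry of least valuation. This shows that the subscheme $f=0$ of $\PP^{N-1}_{\OO_H}$ has points modulo every power of $\pi$. It has an $\OO_H$-point by (A2).
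\end{proof}

\subsection{Unramified extensions of $k$}

\begin{corollary}\label{unram}
The field $k_\kappa$ and the Puiseux field $k_\kappa\{\!\{T\}\!\}=\bigcup_ek_\kappa((T^{1/e}))$ are $C_2$.
\end{corollary}

\begin{proof}
Theorem \ref{thW}, applied to $W(V)\to W(\kappa)$, shows that the completion of $k_\kappa$ is $C_2$. So is $k_\kappa$, by (A1).

The second assertion follows by a standard argument (compare \cite[Theorem A]{GK}). A non-principal ultrapower of $k_\kappa$ has a henselian coarsened valuation whose value group is non-trivial and divisible, and whose residue field $k_1$ has characteristic $0$. The Ax--Kochen--Ershov theorem in residue characteristic $0$ gives elementary equivalences of fields
\[
k_\kappa\equiv k_1\{\!\{T\}\!\}\equiv k_1\{\!\{T'\}\!\}\{\!\{T\}\!\}\equiv k_\kappa\{\!\{T\}\!\}.
\]
The $C_2$-property is preserved by elementary equivalence.
\end{proof}

\section{On the $C_2^1$-property for $p$-adic function fields}\label{sec21}

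We deduce Main Theorem \ref{MTA} from the following statement, which is not restricted to hypersurfaces.

\begin{theorem}\label{th21}
Let $K$ be the function field of a curve over $k$, and let $Z$ be a projective $K$-scheme that has a point over every $C_2$ field containing $K$. Then $N_1(Z/K)=K^\times$.
\end{theorem}

\subsection{Proof of Theorem \ref{th21}}

\subsubsection{Step 0: Reducing to the projective line}
The group $K^\times$ is generated by the elements $-t$ with $t$ transcendental over $k$. Fix such a $t$. Finite extensions of $C_2$ fields are $C_2$, so the Weil restriction $Z'$ of $Z$ to $k(t)$ again satisfies the hypothesis. Norms commute with base change, so $N_1(Z'/k(t))\subset N_1(Z/K)$. We may thus assume $K=k(t)$.

Fix an infinite algebraic extension $\kappa/\F$. It suffices to prove:
\begin{equation}\label{goal}
-t\in N_1(Z/l(t))\quad\text{for some finite subextension $l$ of }k_\kappa/k.
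\end{equation}
Indeed, this gives $(-t)^{[l:k]}\in N_1(Z/k(t))$. Taking for $\kappa$ the $\Z_2$-extension and then the $\Z_3$-extension of $\F$, we get two coprime exponents.

\subsubsection{Step 1: Soluble points}
Let $H$ be an extension of $k$. We say that $a\in\PP^1(H)$ is \emph{soluble over $H$} if it lifts to an $H$-point of a smooth $\PP^1_k$-scheme whose generic fibre admits a $k(t)$-morphism to $Z$. This is preserved by extensions of $H$.

\begin{lemma}\label{crit}
An element $a\in H$ is soluble over $H$ in each of the following cases:
\begin{itemize}
\item[(i)] $a$ is transcendental over $k$, and $Z(H)\neq\emptyset$ for the embedding $t\mapsto a$;
\item[(ii)] $a$ is algebraic over $k$, and $Z(H((T)))\neq\emptyset$ for the embedding $t\mapsto a+T$.
\end{itemize}
\end{lemma}

\begin{proof}
By (A3), the ring $H$ in case (i), and $H[[T]]$ in case (ii), is a filtered colimit of smooth $k[t]$-algebras $A$. The given point of $Z$ is defined over $A\otimes_{k[t]}k(t)$ for one of them, and the map $A\to H$ lifts $a$.
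\end{proof}

Fix a non-principal ultrafilter $\mathcal U$ on $\mathbb N$. The \emph{limit} of a sequence $(H_n)$ of complete fields over $k$ is the ring of bounded sequences in $\prod_nH_n$, modulo those with $\lim_{\mathcal U}|x_n|=0$. It is a complete field over $k$ for the absolute value $\lim_{\mathcal U}|x_n|$.

\begin{lemma}\label{limit}
Let $a_n\in\OO_{H_n}$. If no $a_n$ is soluble over $H_n$, then $a=(a_n)$ is not soluble over the limit $H$.
\end{lemma}

\begin{proof}
Suppose that $a$ lifts to a smooth scheme as in the definition. After shrinking, this scheme is defined in $\mathbb A^1\times\mathbb A^e$ by equations $g_1=\cdots=g_b=0$, and a $b\times b$ minor $\Delta$ of $\partial g/\partial y$ is invertible on it. Let $(a,y)$ be the lift. After scaling, $g_i\in\OO[t,y]$ and $|y|<1$. Write $y=(y_n)$. For $\mathcal U$-almost all $n$, we have $|y_n|\leq1$ and $\max_i|g_i(a_n,y_n)|<|\Delta(a_n,y_n)|^2$. By Hensel's lemma, $a_n$ is soluble.
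\end{proof}

\subsubsection{Step 2: A local-global principle for norms}

\begin{proposition}\label{patch}
Let $C\to\PP^1_k$ be a finite morphism from a smooth projective connected curve. Assume that, for every complete field $H$ over $k$, all points in the image of $C(H)$ are soluble over $H$. Then $N_1(Z/k(C))=k(C)^\times$.
\end{proposition}

\begin{proof}
Let $w\in C^\an$. The canonical point of $C(\mathcal H(w))$ lifts to a smooth $C$-scheme $X$ whose generic fibre maps to $Z$. We may assume that $X$ is \'etale over $\mathbb A^e_C$. The $\mathcal H(w)$-points of $X$ above $w$ have a non-empty open image in $\mathcal H(w)^e$. By density, this image contains the value at $w$ of a rational section of $\mathbb A^e_C\to C$. Pulling $X$ back along this section gives an \'etale $C$-scheme with an $\mathcal H(w)$-point above $w$.

We thus get a finite covering of $C$ that has an analytic section near $w$, and over whose function field $Z$ has a point. By compactness, there is an \'etale $k(C)$-algebra $L$ with $Z(L)\neq\emptyset$ such that, for every $w$, the algebra $L_w=\mathcal M_w\otimes_{k(C)}L$ has $\mathcal M_w$ as a factor. We show that $N:L^\times\to k(C)^\times$ is onto.

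For an \'etale $k(C)$-algebra $E$, let $\mathcal F_E=(\mathcal M\otimes_{k(C)}E)^\times$. This is the direct image of the sheaf $\mathcal M^\times$ of $D^\an$, where $D$ is the normalization of $C$ in $E$. On $D^\an$, the quotient $\mathcal M^\times/\OO^\times$ is a direct sum of skyscraper sheaves, so it has no $H^1$. Its global sections surject onto $H^1(D^\an,\OO^\times)=\mathrm{Pic}(D)$. Direct images by finite maps are exact, and so
\[
H^0(C^\an,\mathcal F_E)=E^\times,\qquad H^1(C^\an,\mathcal F_E)=0.
\]

The norm $\mathcal F_L\to\mathcal M^\times$ is surjective on stalks. Let $\mathcal T$ be its kernel. The quotient of the two norms from $L\otimes L$ to $L$ defines a map $\mathcal F_{L\otimes L}\to\mathcal T$, which is also surjective on stalks. Indeed, write $L_w=\mathcal M_w\times L'$ and let $b\in L_w^\times$ have norm $1$. The two norms of
\[
(b,1)\in L_w\times(L_w\otimes L')=L_w\otimes L_w
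\]
are $b$ and $1$. Since $H^2$ vanishes on $C^\an$, it follows that $H^1(C^\an,\mathcal T)=0$. So the norm is surjective on global sections.
\end{proof}

\subsubsection{Step 3: Reducing to an annulus}
By Corollary \ref{unram}, there is $e\geq1$ such that $Z$ has points over $k_\kappa((t^{1/e}))$ and $k_\kappa((t^{-1/e}))$. The norm of $-t^{1/e}$ is $-t$. In proving \eqref{goal}, we may therefore replace $k(t)$ by $k(t^{1/e})$ and assume $e=1$. Lemma \ref{crit}(ii), applied in the coordinates $t$ and $1/t$, shows that $0$ and $\infty$ are soluble over $k_\kappa$. After replacing $k$ by a finite subextension of $k_\kappa$, they are soluble over $k$.

By Lemma \ref{limit}, in the same two coordinates, there are now real numbers $0<\alpha\leq\beta$ such that, for every complete field $H$ over $k$:
\begin{equation}\label{ann}
\text{if $a\in\PP^1(H)$ is not soluble over $H$, then }\alpha\leq|a|\leq\beta.
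\end{equation}
If $n_0$ is the degree of a closed point of $Z$, then $\pi^{n_0}\in N_1(Z/l(t))$ for all $l$. So we may multiply the coordinate $t$ by a large power of $\pi^{n_0}$, and assume that $\beta<1$.

\subsubsection{Step 4: Solving the problem locally}
In the construction of Section \ref{secW}, take for $\sigma$ a lift of the Artin symbol of the uniformizer $-u$ of $\F((u))$.

\begin{lemma}\label{local}
Let $H$ be a complete field over $k$ and let $\theta:W(V)\to\OO_H$ be an $\OO$-algebra homomorphism with $0<|\theta([u])|<1$. Then $\theta([u])$ is soluble over $H$.
\end{lemma}

\begin{proof}
We may assume that the image of $\theta$ generates a dense subfield. By Theorem \ref{thW}, $H$ is $C_2$. If $\theta([u])$ is transcendental over $k$, Lemma \ref{crit}(i) applies. Otherwise $H$ is $C_1$, so $H((T))$ is $C_2$ and Lemma \ref{crit}(ii) applies.
\end{proof}

\subsubsection{Step 5: Constructing the curve}
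Write $\kappa=\bigcup_j\F_j$ as an increasing union of finite extensions of $\F$. Let $Q_j=|\F_j|$ and $k_j=k_{\F_j}$. Write the maximal separable extension of $\F((u))$ fixed by $\sigma$ as an increasing union of finite extensions $F_j$.

Each $F_j$ is totally ramified, and $-u$ is a norm from it by local class field theory and the norm limitation theorem \cite[Chapters XI and XIII]{SerLF}. So $F_j$ is generated by a root of an Eisenstein polynomial $P_j(u,X)$, monic in $X$, with constant term $-u$. By Krasner's lemma, we may take $P_j\in\F[u,X]$. The ring of integers of $\F_jF_j$ is
\[
A_j=\F_j[[u]][X]/(P_j),
\]
and $V$ is the increasing union of the perfections $V_j$ of the $A_j$.

Lift $P_j$ to $\tilde P_j\in\OO[T,X]$, monic in $X$, Eisenstein at $T$ and with constant term $-T$. Let $C_j$ be the smooth projective curve with function field $k_j(T)[X]/(\tilde P_j)$. For $n\geq1$, let $\varphi_{j,n}:C_j\to\PP^1_k$ be given by $t=T^{Q_j^n}$. The norm of $-X$ to $k_j(T)$ is $-T$, so its norm to $k_j(t)$ is $-t$. Hence \eqref{goal}, and with it Theorem \ref{th21}, follows from Proposition \ref{patch} and the next statement.

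\begin{proposition}
One of the morphisms $\varphi_{j,n}$ satisfies the hypothesis of Proposition \ref{patch}.
\end{proposition}

\begin{proof}
Suppose that none does. Fix $j$ and write $Q=Q_j$. For each $n$, there are a complete field $H_n$ over $k_j$ and a point of $C_j(H_n)$ whose image $a_n$ is not soluble. By \eqref{ann}, $\alpha\leq|a_n|\leq\beta<1$. The values $T_n,X_n$ of $T,X$ at this point therefore lie in $\OO_{H_n}$, and $T_n$ is nilpotent modulo $\pi$. We get $\F_j$-algebra homomorphisms
\[
\phi_n:A_j\to\OO_{H_n}/\pi,\qquad u\mapsto T_n,\quad X\mapsto X_n.
\]

Let $H^{(j)}$ be the limit of the $H_n$. For $b\in V_j$, we have $b^{Q^n}\in A_j$ for large $n$. So $b\mapsto(\phi_n(b^{Q^n}))_n$ is an $\F$-algebra homomorphism $V_j\to\OO_{H^{(j)}}/\pi$. Let $\theta_j:W(V_j)\to\OO_{H^{(j)}}$ be its lift. The image of $u^{1/Q^m}$ is represented by the sequence $(T_n^{Q^{n-m}})_n$, whose $Q^m$-th power is $(a_n)$. By (W3), $\theta_j([u])=(a_n)$. By Lemma \ref{limit}, this element is not soluble over $H^{(j)}$.

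Now let $H$ be the limit of the $H^{(j)}$. The reductions of the $\theta_j$ define a homomorphism $V\to\OO_H/\pi$, which lifts to $\theta:W(V)\to\OO_H$. The image of $u^{1/p^m}$ is represented by $(\theta_j([u^{1/p^m}]))_j$, so (W3) gives $\theta([u])=(\theta_j([u]))_j$. This element has absolute value in $[\alpha,\beta]$, and it is not soluble by Lemma \ref{limit}. This contradicts Lemma \ref{local}.
\end{proof}

\subsection{Proof of Main Theorem \ref{MTA}}

\begin{proof}
Let $K/k$ be finitely generated of transcendence degree $m$. Its finite extensions are of the same kind, so it is enough to consider a hypersurface $Z$ over $K$. Let it be defined by a form $f$ of degree $d$ in $N$ variables.

Assume $N>d^{m+2}$. Let $\ell$ be a prime and let $\kappa$ be the $\Z_\ell$-extension of $\F$. By Corollary \ref{unram}, the field $k_\kappa K$ is $C_{m+2}$. So $Z$ has a point over an extension of $K$ of $\ell$-power degree. Two values of $\ell$ give a zero-cycle of degree $1$.

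Assume $N>d^{m+1}$. The case $m=0$ is in \cite{Wit}, so let $m\geq1$. It suffices to show that $N_1(Z/K)$ contains every $a\in K$ transcendental over $k$. We use the Tsen--Lang construction, as in \cite{GS}. Let $K_0$ be the algebraic closure of $k(a)$ in $K$, and write $K$ as an extension of degree $e$ of $K_0(x_1,\ldots,x_{m-1})$. Fix a basis of this extension. Look for zeros of $f$ whose coordinates in this basis are polynomials of degree at most $b$ in each $x_i$. This gives a system over $K_0$ of at most $e(db+b_0)^{m-1}$ forms of degree $d$ in $Ne(b+1)^{m-1}$ variables, with $b_0$ independent of $b$. For large $b$, the number of variables exceeds $d^2$ times the number of forms.

Let $Z_0$ be the projective $K_0$-scheme so defined. By Theorem \ref{th21}, $a\in N_1(Z_0/K_0)$. If $L/K_0$ is finite and $Z_0(L)\neq\emptyset$, then $f$ has a non-trivial zero over $K\otimes_{K_0}L$, which is a field because $K/K_0$ is regular. Hence $N_1(Z_0/K_0)\subset N_1(Z/K)$.
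\end{proof}

\section{On the $C_1^2$-property for $p$-adic function fields}\label{sec12}

In this section $C$ is a smooth projective geometrically integral $k$-curve, with function field $K$.

\begin{theorem}\label{th12}
If $Z\subset\PP^n_K$ is a hypersurface of degree $d\leq n$, then $N_2(Z/K)=\K_2(K)$.
\end{theorem}

When $C(k)\neq\emptyset$, this is contained in the second main theorem of \cite{ILA}. We will use that case.

\subsection{Proof of Theorem \ref{th12}}

\subsubsection{Step 1: Solving the local problem}

\begin{lemma}\label{detect}
Let $L$ be a complete discretely valued field of characteristic $0$ whose residue field $\lambda$ is a global function field. Let $Z\subset\PP^n_L$ be a hypersurface of degree $d\leq n$, and let $\Phi$ be a Galois module split by a finite extension. If $c\in H^1(L,\Phi)$ vanishes over every finite extension $L'$ with $Z(L')\neq\emptyset$, then $c=0$.
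\end{lemma}

\begin{proof}
Choose a finite Galois extension $L_1/L$ splitting $\Phi$, with group $G$, such that $c\in H^1(G,\Phi)$. Let $g_1,\ldots,g_e$ generate $G$. The field $\lambda$ is countable and Hilbertian. Hence almost every $e$-tuple in its absolute Galois group generates a free profinite group of rank $e$ whose fixed field is PAC \cite[Theorems 18.5.6 and 18.6.1]{FJ}. We can choose such a tuple $(\sigma_i)$ so that $\sigma_i$ and $g_i$ agree on the maximal unramified subextension of $L_1$, since this condition has positive measure. Then there are $\tilde\sigma_i\in\Gal(\bar L/L)$ lifting both $\sigma_i$ and $g_i$.

The closed group generated by the $\tilde\sigma_i$ has $e$ generators and maps onto a free profinite group of rank $e$. This map is therefore bijective, and the group meets the inertia trivially. So its fixed field $H$ is of type (T). As $\chi(Z,\OO_Z)=1$, (T2) gives a zero-cycle of degree $1$ on $Z_H$. Restriction and corestriction show that $c$ vanishes over $H$. But $\Gal(\bar L/H)\to G$ is onto, so $H^1(G,\Phi)\to H^1(H,\Phi)$ is injective.
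\end{proof}

\subsubsection{Step 2: Choosing extensions of constants}
Fix $x\in\K_2(K)$ and a graph $\Gamma$ as in (B2). For an edge $e$ of $\Gamma$, let $k_e$ be the fixed field of its stabilizer. Given finite extensions $l_1,\ldots,l_r$ of $k$, set $E=\prod_il_iK$. The module $\hat T=\Z[E/K]/\Z$ is then defined over $k$.

\begin{lemma}\label{choice}
One can choose the $l_i$ so that $C(l_i)\neq\emptyset$ for all $i$, the class of $x$ lies in $\Sha(E/K)$, and $H^1(k_e,\hat T)=0$ for every edge $e$.
\end{lemma}

\begin{proof}
Start with the residue fields of a non-empty finite set of closed points containing all those where $x$ has a non-zero residue. For $v$ in this set, $K_v$ is a factor of $E\otimes_KK_v$. At the other points, $x$ has trivial residue, so it is a local norm from any extension of constants by \cite[Lemma 3.4]{ILA}. Thus $x\in\Sha(E/K)$, and this remains true when fields are added.

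The finite group $H^1(k_e,\hat T)$ consists of the characters of $\Gal(\bar k/k_e)$ that vanish over all the $k_e\otimes_kl_i$. Let $\psi$ be a non-zero element. A point of $e$ is fixed by $\Gal(\bar k/k_e)$, so its image in $C_{k_e}^\an$ has a single preimage in every extension of constants. Hence $\psi$ does not split there. By (B1), $\psi$ is non-zero over the residue field of some closed point of $C_{k_e}$. Adding this field makes $H^1(k_e,\hat T)$ strictly smaller, and does not enlarge the groups attached to the other edges. After finitely many steps they all vanish.
\end{proof}

\subsubsection{Step 3: Computation of a Tate--Shafarevich group}
Fix the $l_i$ as in Lemma \ref{choice}. Let $\Sigma$ be the set of finite extensions $K'/K$ with $Z(K')\neq\emptyset$.

\begin{proposition}\label{inj}
The restriction map $\overline{\Sha^2(K,\hat T)}\to\prod_{K'\in\Sigma}\overline{\Sha^2(K',\hat T)}$ is injective.
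\end{proposition}

\begin{proof}
Set $\Phi=\hat T\otimes\Q/\Z$, so that $\Sha^2(-,\hat T)=\Sha^1(-,\Phi)$. Let $k'/k$ be a finite Galois extension, with group $G$, that splits $\hat T$ and is large enough for (B2). Let $c\in\Sha^1(K,\Phi)$ map into the maximal divisible subgroup of $\Sha^1(K',\Phi)$ for every $K'\in\Sigma$.

\emph{Substep 1: $c$ vanishes at the vertices.} Let $w\in C^\an$ be the image of a vertex of $\Gamma$. The field $L=\mathcal H(w)$ is as in Lemma \ref{detect}. Let $L'/L$ be finite with $Z(L')\neq\emptyset$. By Krasner's lemma and (A1), $L'$ is a completion of some $K'\in\Sigma$. By (B1) applied to $k'K'$, every element of $\Sha^1(K',\Phi)$ vanishes over $k'L'$. So the image of $\Sha^1(K',\Phi)$ in $H^1(L',\Phi)$ is killed by $|G|$, and its divisible subgroup maps to $0$. Thus $c$ vanishes over $L'$. By Lemma \ref{detect}, it vanishes over $\mathcal H(w)$.

\emph{Substep 2: $c$ lies in a divisible subgroup.} Let $\tilde K$ be the union of the function fields of the finite connected topological coverings of $C_{k'}^\an$. Let $\Pi$ be the extension of $G$ by $\pi_1(\Gamma)$ formed by the pairs consisting of an element of $G$ and a lift of its action to the universal covering tree of $\Gamma$. By (B2), $\Gal(\tilde K/K)$ is the profinite completion of $\Pi$. The stabilizers of vertices and edges of the tree map isomorphically to the stabilizers $G_w$ and $G_e$ of their images in $\Gamma$. The former are decomposition groups at the vertices.

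By (B1), $c$ vanishes over $\tilde K$. Since $\Pi$ is finitely generated and $\Phi$ is a union of finite modules, we have
\[
c\in H^1(\tilde K/K,\Phi)=H^1(\Pi,\Phi).
\]
The action on the tree gives an exact sequence \cite[II.2.8]{SerT}
\[
\bigoplus_e\Phi^{G_e}\xrightarrow{\ \partial\ }H^1(\Pi,\Phi)\to\bigoplus_wH^1(G_w,\Phi),
\]
where the sums run over representatives of the orbits of edges and vertices. By Substep 1 and the injectivity of inflation, $c\in\operatorname{im}\partial$.

By Lemma \ref{choice}, $H^1(G_e,\hat T)=0$, so $\Phi^{G_e}$ is a quotient of $(\hat T\otimes\Q)^{G_e}$. Hence $\operatorname{im}\partial$ is divisible. Finally, $\tilde K/k'K$ splits at all closed points. The image of $H^1(\Pi,\Phi)$ in each $H^1(K_v,\Phi)$ is therefore killed by $|G|$, and so $\operatorname{im}\partial\subset\Sha^1(K,\Phi)$.
\end{proof}

\subsubsection{Step 4: Proof of Theorem \ref{th12}}

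\begin{proof}
By Proposition \ref{inj} and the duality \eqref{PT}, the group $\Sha(E/K)$ is generated by norms from the fields of $\Sigma$. By Lemma \ref{choice}, we get
\[
x\in N_2(Z/K)+\sum_iN_{l_iK/K}(\K_2(l_iK)).
\]
Since $C(l_i)\neq\emptyset$, we have $\K_2(l_iK)=N_2(Z/l_iK)$ by \cite{ILA}. Hence $x\in N_2(Z/K)$.
\end{proof}

\subsection{Proof of Main Theorem \ref{MTB}}

\begin{proof}
Let $K$ be the function field of a $p$-adic curve. It is $C_3^0$ and $C_2^1$ by Main Theorem \ref{MTA}. It is $C_1^2$ by Theorem \ref{th12}, applied to each finite extension over its own field of constants. It is $C_0^3$ because its cohomological dimension is $3$ (see \cite{KK} and the introduction of \cite{ILA}). So it is $C_i^q$ whenever $i+q\geq3$.

The converse is classical. We recall it in any transcendence degree $m$, which also shows that Main Theorem \ref{MTA} is optimal. After a finite extension, $K$ is the function field of a variety with a smooth rational point over a $p$-adic field. The non-split quaternion algebra over that field and a system of parameters at the point give a non-zero symbol $(a_1,\ldots,a_{m+2})\in H^{m+2}(K,\Z/2\Z)$. Let $i+q\leq m+1$, and let $Z$ be the Pfister quadric attached to $a_1,\ldots,a_{i+1}$. It lies in $\PP^n_K$ with $n=2^{i+1}-1\geq2^i$. The symbol $(a_1,\ldots,a_{i+1})$ vanishes over every field where $Z$ has a point. By the projection formula, cup product with it kills $N_q(Z/K)$. Hence $\{a_{i+2},\ldots,a_{i+q+1}\}\notin N_q(Z/K)$, and $K$ is not $C_i^q$.
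\end{proof}

\end{document}
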